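\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\bk}{\bar{k}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\loc}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\mC}{mC}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\bott}{bot}
\DeclareMathOperator{\topp}{top}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
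\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Rational curves in flag manifolds and Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every flag manifold $G/P$, we compute equivariant $K$-theoretic invariants
defined by logarithmic differential forms on its spaces of rational curves.
Twisted by an ample line bundle and summed over all degrees, they are exactly
the Macdonald polynomials. The associated $J$-function is, up to an explicit
product, the Harish-Chandra series of Macdonald's difference operator.
Results of this kind were known in type $A$, and in other types at special
values of $t$. The proof is the same in all types, and rests on an affine
Hecke algebra recursion for motivic Chern classes.
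\end{abstract}

\maketitle

\section{Introduction.}

Let $G$ be a simple, simply-connected complex algebraic group, and let $Y=G/P$
be one of its flag manifolds. In cohomology, a divisor affects a count of
rational curves in $Y$ only through its degree on the curves. In $K$-theory, a
line bundle has a much richer effect. Lenart, Naito, Sagaki, and Xu \cite{LNSX}
computed the $3$-point $K$-theoretic Gromov-Witten invariants of $Y$ in which one
insertion is a Schubert divisor. They showed that the divisor axiom conjectured
by Buch and Mihalcea holds when $\pair{\varpi_i}{\theta^\vee}=1$, and that in
general it is corrected by a sum over quantum Lakshmibai-Seshadri (QLS) paths.

These paths are a model for the Macdonald polynomials $P_\lambda(X;q,t)$ at $t=0$
\cite{LNSSS}. The same specialization governs the $K$-theoretic $J$-function of
$G/B$ \cite{GL,BF1} and the sections of line bundles on spaces of quasi-maps
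\cite{BF2,Kat1}. This points to a more basic problem.

\begin{que}\label{que}
Are the Macdonald polynomials and Macdonald functions of $G$, with both
parameters $q$ and $t$, $K$-theoretic invariants of the spaces of rational
curves in its flag manifolds?
\end{que}

Braverman, Finkelberg, and Shiraishi \cite{BFS} gave a positive answer for
$G=\SL_N$. In their work, $t$ records the degree of a differential form on
Laumon's smooth compactification of the space of maps $\BP^1\to G/B$. Laumon
spaces exist only in type $A$, and for general $G$ they proposed a conjecture
involving perverse coherent sheaves on an arc space.

We answer Question~\ref{que} for all $G$ and all $P$. The idea is to use
logarithmic forms, for which no preferred compactification is needed. Let
$\Mor_d$ be the variety of maps $\BP^1\to Y$ of degree $d$. It is acted on by
$T\times\BC^*$, where $T\subset G$ is a maximal torus and $\BC^*$ rotates $\BP^1$.
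Given a smooth stable subvariety $U\subset\Mor_d$, choose an equivariant smooth
compactification $\bar U$ that maps to the space of quasi-maps and has a simple
normal crossing boundary $D$. A line bundle on $Y$ of weight $\lambda$ gives a
line bundle $\CO(\lambda)$ on the space of quasi-maps, and
\begin{equation}\label{eq:chi}
\chi_t(U,\lambda)=\sum_{p\ge0}(-t)^p\,
\chi^{T\times\BC^*}\bigl(\bar U,\ \Omega^p_{\bar U}(\log D)(-D)\otimes\CO(\lambda)\bigr)
\end{equation}
is independent of $\bar U$. Let $M_d\subset\Mor_d$ consist of the maps with
$f(0)=eP$. Our first result (Theorem~\ref{thm:poly}) says that, if $\lambda$ is
ample on $Y$, then
\begin{equation}\label{eq:intro}
P_\lambda(X;q,t)=\sum_{d}\chi_t(\Mor_d,\lambda),\qquad
E_\lambda(X;q,t)=\sum_{d}\chi_t(M_d,\lambda),
\end{equation}
where $E_\lambda$ is the nonsymmetric Macdonald polynomial. There is no
normalizing factor. The term $d=0$ of the first sum is the Hall-Littlewood
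polynomial, and the remaining terms are its quantum corrections. Every nonzero
dominant weight is ample on exactly one $G/P$, so all $P_\lambda$ arise in this
way. We also determine each term, with arbitrary Schubert cell conditions at $0$
and $\infty$.

Our second result (Theorem~\ref{thm:J}) is a closed formula for the corresponding
$J$-function of every $G/P$, in terms of the Harish-Chandra series of Macdonald's
operator. One consequence is a divisor equation for $G/B$ whose coefficients are
the Pieri coefficients of Macdonald polynomials. Another is that one passes from
$G/B$ to $G/P$ by setting Novikov variables equal to $1$, as in Kato's
homomorphism \cite{Kat2}. The hypothesis $\pair{\varpi_i}{\theta^\vee}=1$ of
\cite{LNSX} reappears as the condition for the quantum corrections in
\eqref{eq:intro} to sum to zero at $t=0$; see Remark~\ref{rem:t0}.

Besides \cite{BFS}, the closest results known to us are the following. Type $A$
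is treated in cohomology in \cite{Neg}, and by quasi-maps to cotangent bundles in
\cite{KZ}. The cohomological theory of $T^*(G/B)$ is computed in all types in
\cite{BMO}. The values $t=0,\infty$ are realized on semi-infinite flag manifolds
in \cite{BF2,Kat1}, and an algebraic categorification of Macdonald polynomials is
given in \cite{KKM}. We do not prove the conjecture of \cite{BFS} about their
particular sheaves. We treat untwisted affine root systems with a single
parameter $t$.

Our main tool is a recursion for motivic Chern classes of spaces of curves. It is
an affine version of the Demazure-Lusztig recursions for Schubert cells
\cite{AMSS,MNS}; the use of the affine simple reflection on spaces of quasi-maps
goes back at least to \cite{Kat1}. The initial conditions come from a limit
argument of the kind used in \cite{Web,FRW}. The passage from the recursion to a
scalar equation follows Cherednik's treatment of quantum Knizhnik-Zamolodchikov
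equations \cite{Che}.

Section~\ref{sec:prelim} collects the background on Macdonald polynomials,
motivic Chern classes, and spaces of curves. The theorems and their consequences
are stated in Section~\ref{sec:main}, and the theorems are proved in
Section~\ref{sec:proofs}.

\section{Preliminaries.}\label{sec:prelim}

\subsection{Notation for root systems.}
Fix $T\subset B\subset P\subsetneq G$, and let $B^-$ be the opposite Borel
subgroup. We write $\Delta\supset\Delta^+$ for the roots and positive roots,
$\alpha_i$ and $\varpi_i$ ($i\in I$) for the simple roots and fundamental
weights, $\theta$ for the highest root, and $\rho$ for the half-sum of
$\Delta^+$. The Weyl group is $W$, with longest element $w_\circ$. The weight,
root, and coroot lattices are $\Lambda$, $Q$, and $Q^\vee$. We put
$Q^+=\sum_i\BZ_{\ge0}\alpha_i$, and write $\nu\le\mu$ if $\mu-\nu\in Q^+$.

The Levi subgroup of $P$ has simple roots indexed by $L\subset I$, positive
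roots $\Delta_L^+$, and half-sum $\rho_L$. Let $W^L$ be the set of minimal
representatives of $W/W_L$, and put $K=I\setminus L$. Then $H_2(Y;\BZ)=\BZ^K$.

Put $I_\af=I\sqcup\{0\}$ and $\alpha_0=\delta-\theta$. The affine Weyl group
$W_\af=\langle s_j\mid j\in I_\af\rangle$ acts on $\Lambda\oplus\BZ\delta$, with
the convention $\pair{\mu+n\delta}{(\alpha+m\delta)^\vee}=\pair{\mu}{\alpha^\vee}$.
It contains the translations $\tau_\beta:\mu\mapsto\mu-\pair{\mu}{\beta}\delta$
for $\beta\in Q^\vee$, and $s_0=\tau_{\theta^\vee}s_\theta$.

We regard $\Lambda\oplus\BZ\delta$ as the character lattice of
$\BT=T\times\BC^*$. We write $X^\mu\in R(\BT)$ for the class of the character
$-\mu$, and put $q=X^\delta$. For $\gamma\neq0$, set
\[
k(\gamma)=\frac{1-tX^\gamma}{1-X^\gamma},\qquad\text{so that}\qquad
k(\gamma)+k(-\gamma)=1+t .
\]
Finally, $(a;q)_n=\prod_{m=0}^{n-1}(1-aq^m)$ for $0\le n\le\infty$.

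\subsection{Macdonald polynomials.}
Our reference is \cite[Chapters 4 and 5]{Mac2}. The Demazure-Lusztig operators are
\begin{equation}\label{eq:DL}
T_j=ts_j+\partial_j,\qquad
\partial_j=(1-t)\frac{s_j-1}{1-X^{\alpha_j}}=(1-k(-\alpha_j))(s_j-1)
\qquad(j\in I_\af).
\end{equation}
They satisfy the braid relations, so $T_u$ is defined for $u\in W_\af$. For
dominant $\beta\in Q^\vee$, put $\mathsf Y^\beta=T_{\tau_\beta}$.

Let $\lambda$ be dominant. Let $\Pi(\lambda)$ be the set of $\mu\in\lambda+Q$ in
the convex hull of $W\lambda$, and put
$\Pi^\circ(\lambda)=\Pi(\lambda)\setminus W\lambda$. The nonsymmetric Macdonald
polynomial $E_\lambda(X;q,t)$ is the unique common eigenvector of the
$\mathsf Y^\beta$ of the form
\begin{equation}\label{eq:E}
X^\lambda+\sum_{\mu\in\Pi^\circ(\lambda)}c_\mu X^\mu .
\end{equation}
If the stabilizer of $\lambda$ is $W_L$, then the symmetric Macdonald polynomial is
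\begin{equation}\label{eq:P}
P_\lambda(X;q,t)=\sum_{w\in W^L}T_wE_\lambda(X;q,t).
\end{equation}
Indeed, the sum is a multiple of $P_\lambda$ by \cite[Section 5.7]{Mac2}, and
\eqref{eq:DL} shows that $X^{w\lambda}$ is the only extremal term of
$T_wE_\lambda$.

\subsection{The Harish-Chandra series.}
For a long root $\gamma$ with coroot $\beta\in W\theta^\vee$, put
\[
A_\beta=k(\gamma-\delta)\prod_{\alpha\in\Delta,\ \pair{\alpha}{\beta}>0}k(\alpha).
\]
Macdonald's operator $\sum_{\beta\in W\theta^\vee}A_\beta(\tau_\beta-1)$ has the
polynomials $P_\lambda(X;q^{-1},t)$ as eigenfunctions \cite{Mac1}. Take variables
$\sQ=(\sQ_i)_{i\in I}$, write $\sQ^\beta=\prod_i\sQ_i^{\pair{\varpi_i}{\beta}}$,
and let
\[
\mathcal D=\sum_{\beta\in W\theta^\vee}A_\beta\,(\sQ^\beta\tau_\beta-1)
\]
act on power series in the $X^{-\alpha_i}$. The constant term of $A_\beta$ is
$t^{\pair{\rho}{\theta^\vee+\beta}}$. Hence $\mathcal D$ is triangular on the
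monomials $X^{-\nu}$, $\nu\in Q^+$, with diagonal entries
\[
\varepsilon_\nu=\sum_{\beta\in W\theta^\vee}t^{\pair{\rho}{\theta^\vee+\beta}}
\bigl(\sQ^\beta q^{\pair{\nu}{\beta}}-1\bigr).
\]
For $\mu\in\Lambda$, let $q^{-\mu}$ be the point $\sQ_i=q^{-\pair{\mu}{\alpha_i^\vee}}$.

\begin{lem}\label{lem:HC}
There is a unique series $\Gamma(X;\sQ)=\sum_{\nu\in Q^+}\Gamma_\nu X^{-\nu}$ with
$\Gamma_0=1$ that is an eigenvector of $\mathcal D$. The $\Gamma_\nu$ lie in
$\BC(q,t,\sQ)$ and are regular at every point $q^{-\mu}$. Uniqueness persists after
specializing $\sQ=q^{-\mu}$, or after specializing $\sQ_j=1$ for $j\in L$. For
dominant $\lambda$,
\begin{equation}\label{eq:spec}
X^\lambda\,\Gamma(X;q^{-\lambda})=P_\lambda(X;q^{-1},t).
\end{equation}
\end{lem}

\begin{proof}
Let $\nu\in Q^+\setminus\{0\}$. Put $\sQ=q^{-\mu}$ in
$\varepsilon_\nu-\varepsilon_0$, and take the mixed derivative in $q$ and $t$ at
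$q=t=1$. The result is $\sum_\beta\pair{\rho}{\beta}\pair{\nu}{\beta}$, which is a
positive multiple of the invariant inner product $(\rho,\nu)>0$. So
$\varepsilon_\nu-\varepsilon_0$ is nonzero at every $q^{-\mu}$, including
$\sQ=(1,\dots,1)$. All assertions except the last now follow from triangularity.
The last follows from uniqueness.
\end{proof}

This is the Harish-Chandra series of Macdonald theory; see \cite{LS}.

\subsection{Motivic Chern classes.}
Let $Z$ be a smooth quasi-projective $\BT$-variety. By \cite{BSY}, and by
\cite{AMSS,FRW} in the equivariant case, each equivariant morphism $U\to Z$ has a
class $\mC(U\to Z)\in K_\BT(Z)[t]$. This class is additive under decompositions
of $U$ into stable locally closed subsets, commutes with proper pushforward in
$Z$, and satisfies
\[
\mC(Z\xrightarrow{\ \mathrm{id}\ }Z)=\lambda_{-t}(\Omega_Z^1):=\sum_p(-t)^p[\Omega_Z^p].
\]
By additivity, it is defined for stable constructible subsets of $Z$. Suppose that
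$U=\bar U\setminus D$, where $\bar U$ is smooth, $f:\bar U\to Z$ is proper, and $D$
has simple normal crossings. Then inclusion-exclusion gives
\begin{equation}\label{eq:log}
\mC(U\to Z)=f_*\bigl(\lambda_{-t}(\Omega^1_{\bar U}(\log D))\otimes\CO(-D)\bigr).
\end{equation}

\subsection{Spaces of rational curves on $G/P$.}
For $i\in K$, let $V_i$ be the irreducible representation of highest weight
$\varpi_i$, with extremal weight vectors $v_{w\varpi_i}$. We embed $Y$ in
$\prod_{i\in K}\BP(V_i)$. Let $s$ be the coordinate on $\BP^1$, and put
\[
\bP=\prod_{i\in K}\BP\bigl(V_i\otimes\BC[s,s^{-1}]\bigr),
\]
where $v\otimes s^n$ has weight $\mathrm{wt}(v)+n\delta$. This is an increasing
union of finite-dimensional $\BT$-stable products of projective spaces. For
$\lambda=\sum_{i\in K}\lambda_i\varpi_i$, let $\CO(\lambda)$ be the exterior product
of the $\CO(\lambda_i)$, with its natural linearization.

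A map $f:\BP^1\to Y$ of degree $d\in\BZ_{\ge0}^K$ is given by vectors
$p_i\in V_i\otimes\BC[s]$ of degree $d_i$ with no zeros in $\BC$. They are unique
up to scalars, so $\Mor_d$ is a $\BT$-stable subvariety of $\bP$. For
$w,v\in W^L$, put
\[
\Mor_d(w,v)=\{f\in\Mor_d\mid f(0)\in BwP/P,\ f(\infty)\in B^-vP/P\},\qquad
M_d=\bigsqcup_{v}\Mor_d(e,v).
\]

Let $\CK$ be the direct limit, under pushforward, of the equivariant $K$-groups of
the finite-dimensional pieces of $\bP$, with scalars extended to the fraction field
of $R(\BT)[t]$. A stable constructible set $U$ in such a piece has a motivic Chern
class $[U]\in\CK$, and we put
\[
\chi_t(U,\lambda)=\chi^\BT\bigl([U]\otimes\CO(\lambda)\bigr)\in\BZ[t,q^{\pm1}][\Lambda].
\]
By \eqref{eq:log}, this agrees with \eqref{eq:chi}.

By the localization theorem, $\CK$ is a direct sum over the components of the fixed
locus. For an isolated fixed point $x$, let $\loc{U}{x}$ be the coefficient of
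$[\CO_x]$ in $[U]$. The constant map $e=([v_{\varpi_i}])_{i\in K}$ is such a point.
The \emph{$J$-function} of $Y$ is
\[
J^Y(\sQ)=\sum_{d\in\BZ_{\ge0}^K}\sQ^d\,\loc{M_d}{e}.
\]
Concretely, $M_d$ lies in the affine space of tuples with $p_i(0)=v_{\varpi_i}$ and
$\deg p_i\le d_i$, and $\loc{M_d}{e}$ is the character of the cohomology of its
motivic Chern class on that space. From now on $\sQ_j=1$ for $j\in L$.

\section{Main Results.}\label{sec:main}

\subsection{Statements of the main results.}

\begin{thm}\label{thm:poly}
Let $\lambda=\sum_{i\in K}\lambda_i\varpi_i$ with all $\lambda_i>0$, and let
$w,v\in W^L$. The series $\sum_d\sQ^d\chi_t(\Mor_d(w,v),\lambda)$ is a rational
function of $\sQ$. It converges $q$-adically at $\sQ=(1,\dots,1)$, and
\[
\sum_{v\in W^L}\ \sum_{d}\chi_t(\Mor_d(w,v),\lambda)=T_wE_\lambda(X;q,t).
\]
In particular,
\[
\sum_d\chi_t(M_d,\lambda)=E_\lambda(X;q,t),\qquad
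\sum_d\chi_t(\Mor_d,\lambda)=P_\lambda(X;q,t).
\]
\end{thm}

The individual invariants $\chi_t(\Mor_d(w,v),\lambda)$ are computed by
\eqref{eq:solve} and \eqref{eq:Tw} below.

\begin{thm}\label{thm:J}
For every $Y=G/P$, the following holds in power series in the $X^{-\alpha_i}${\rm:}
\[
J^Y(\sQ)=\prod_{\alpha\in\Delta^+\setminus\Delta_L^+}
\frac{(tqX^{-\alpha};q)_\infty}{(qX^{-\alpha};q)_\infty}\cdot
\Gamma(X;\sQ)\big|_{\sQ_j=1\ (j\in L)} .
\]
\end{thm}

\begin{ex}\label{ex:P1}
Let $G=\SL_2$ and $\lambda=2\varpi=\alpha$. The point $M_0$ contributes $X^\alpha$.
The variety $M_1$ is the complement of two lines in $\BP^2$, and \eqref{eq:chi}
gives $(1-t)q$. In general, \eqref{eq:solve} gives
$\chi_t(M_d,\lambda)=(1-t)t^{d-1}q^d$ for $d\ge1$. The sum is
\[
X^\alpha+\frac{q(1-t)}{1-qt}=E_\alpha(X;q,t).
\]
The variety $\Mor_1=\mathrm{PGL}_2$ is the complement of a quadric in $\BP^3$. It
contributes $q(1-t^2)$, which is the linear term in $q$ of
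$P_\alpha=X^\alpha+X^{-\alpha}+(1+q)(1-t)/(1-qt)$.
\end{ex}

\subsection{Divisor equations.}
Theorem~\ref{thm:J} shows that each coefficient of $J^Y$, as a series in the
$X^{-\alpha_i}$, is rational in $\sQ$. It also gives the following comparison at once.

\begin{cor}\label{cor:parabolic}
We have
\[
J^{G/B}\big|_{\sQ_j=1\ (j\in L)}=J^{G/P}\cdot\prod_{\alpha\in\Delta_L^+}
\frac{(tqX^{-\alpha};q)_\infty}{(qX^{-\alpha};q)_\infty}.
\]
\end{cor}

In $K$-theory, the divisor equation for a $J$-function takes the form of a
$q$-difference equation in the Novikov variables \cite{GL}. Here it is as follows.
Put $m_\omega=\sum_{\mu\in W\omega}X^\mu$.

\begin{cor}\label{cor:divisor}
For every dominant weight $\omega$,
\[
m_\omega\,J^{G/B}(\sQ)=\sum_{w_\circ\omega\le\nu\le\omega}
c_{\omega,\nu}(\sQ)\,X^\nu\,J^{G/B}(q^{-\nu}\sQ).
\]
Here $c_{\omega,\nu}\in\BC(q,t,\sQ)$ is determined by the following property{\rm:} for
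dominant $\lambda$ and $\lambda+\nu$, the value $c_{\omega,\nu}(q^{-\lambda})$ is the
coefficient of $P_{\lambda+\nu}(X;q^{-1},t)$ in $m_\omega P_\lambda(X;q^{-1},t)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:J}, we may replace $J^{G/B}$ by $\Gamma$. Triangularity gives a
unique expansion
$m_\omega\Gamma(X;\sQ)=\sum_{\nu\le\omega}c_{\omega,\nu}(\sQ)X^\nu\Gamma(X;q^{-\nu}\sQ)$.
By Lemma~\ref{lem:HC}, its coefficients are rational and regular at all $q^{-\mu}$.
Put $\sQ=q^{-\lambda}$ with $\lambda$ dominant. By \eqref{eq:spec} and uniqueness,
we obtain the expansion of $m_\omega P_\lambda$ in Macdonald polynomials. By
orthogonality, $P_{\lambda+\nu}$ can occur there only if $P_\lambda$ occurs in
$m_{-w_\circ\omega}P_{\lambda+\nu}$, which forces $\nu\ge w_\circ\omega$. The points
$q^{-\lambda}$ are Zariski dense, so the other $c_{\omega,\nu}$ vanish.
\end{proof}

For instance, for $Y=\BP^1$ and $z=X^{-\alpha}$, the equation reads
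\[
(1+z)\,J(\sQ)=J(q^{-1}\sQ)+z\,\frac{(1-\sQ)(1-t^2q\sQ)}{(1-t\sQ)(1-tq\sQ)}\,J(q\sQ).
\]

\begin{rem}\label{rem:t0}
If $\varpi_i$ is minuscule, then $\Pi^\circ(\varpi_i)$ is empty. So
Lemma~\ref{lem:limit} below gives $\chi_t(\Mor_d(w,v),\varpi_i)=0$ whenever $d_i>0$.
This is an analog, for every $t$, of the divisor axiom of \cite{LNSX}.

For any $i$, take $K=\{i\}$ and $t=0$. By Theorem~\ref{thm:poly},
$\sum_{d>0}\chi_0(\Mor_d,\varpi_i)$ is $P_{\varpi_i}(X;q,0)$ minus the Weyl character.
By \cite{LNSSS}, this difference vanishes exactly when every QLS path of shape
$\varpi_i$ is an ordinary Lakshmibai-Seshadri path. As recalled in
\cite[Section 2.4]{LNSX}, that is the condition $\pair{\varpi_i}{\theta^\vee}=1$.
\end{rem}

\section{Proofs of Theorems~\ref{thm:poly} and \ref{thm:J}.}\label{sec:proofs}

\subsection{Proof strategy.}
We enlarge the spaces $\Mor_d(w,v)$ to a family on which the loop group acts. Each
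affine simple root then gives a relation among their classes in $\CK$
(Proposition~\ref{prop:rec}). A limit argument determines the leading terms
(Lemma~\ref{lem:limit}). Taking Euler characteristics in the relations gives
Theorem~\ref{thm:poly}. Taking coefficients of fixed points gives
Theorem~\ref{thm:J}.

\subsection{The Hecke recursion.}
Put $\CX=W^L\times\BZ^K$. To $x=(w,a)\in\CX$ we attach the weights
$x_i=w\varpi_i+a_i\delta$, $i\in K$, and the isolated fixed point
$([v_{w\varpi_i}s^{a_i}])_i\in\bP$, which we also call $x$. Thus $e=(e,0)$. The group
$W_\af$ acts on $\CX$ through the weights $x_i$. For $j\in I_\af$, the integers
$\pair{x_i}{\alpha_j^\vee}$ are either all $\ge0$ or all $\le0$. We call $x$
\emph{$j$-neutral} if they all vanish, and otherwise \emph{$j$-positive} or
\emph{$j$-negative} according to their sign.

Let $\CM$ be the set of $p=([p_i])\in\bP$ whose value at every $s\in\BC^*$ is a point
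of $Y$; in particular, no $p_i$ vanishes on $\BC^*$. It is stable under
$G(\BC[s,s^{-1}])$ and $\BT$. Each $p\in\CM$ extends to a map $f_p:\BP^1\to Y$. For
$x=(w,a)$ and $y=(v,b)$, let $R_{x,y}$ be the set of $p\in\CM$ such that the lowest
and highest powers of $s$ in $p_i$ are $s^{a_i}$ and $s^{b_i}$, and
\[
f_p(0)\in BwP/P,\qquad f_p(\infty)\in B^-vP/P.
\]
These sets partition $\CM$. Multiplying each $p_i$ by $s^{a_i}$ identifies
$\Mor_{b-a}(w,v)$ with $R_{x,y}$. Therefore
\begin{equation}\label{eq:transl}
\chi_t(R_{x,y},\lambda)=q^{\sum_i\lambda_ia_i}\chi_t(\Mor_{b-a}(w,v),\lambda),\qquad
\loc{R_{x,y}}{x}=\loc{\Mor_{b-a}(w,v)}{(w,0)} .
\end{equation}

Fix $j\in I_\af$. Let $S_j\subset G(\BC[s,s^{-1}])$ be the copy of $\SL_2$ with root
subgroups $U_{\pm\alpha_j}$. Grade $V_i\otimes\BC[s,s^{-1}]$ by the linear function on
weights that is $0$ on $\alpha_j$ and $1$ on the other affine simple roots. The graded
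pieces are finite-dimensional and $S_j$-stable. For $p\in\bP$, let
$\bott(p),\topp(p)\in\bP$ be the tuples of lowest and of highest homogeneous
components of the $p_i$. Both operations commute with $S_j$ and $\BT$.

\begin{lem}\label{lem:cells}
A point $p\in\CM$ lies in $R_{x,y}$ if and only if $\bott(p)\in U_{\alpha_j}x$ and
$\topp(p)\in U_{-\alpha_j}y$. In that case, all weights occurring in $p_i$ lie in
$x_i+\sum_{l\in I_\af}\BZ_{\ge0}\alpha_l$.
\end{lem}

\begin{proof}
Let $p\in R_{x,y}$. Lift $f_p$ to $G$ on the formal disc at $0$. This gives
$p_i=c_i(s)\,g\,v_{w\varpi_i}s^{a_i}$, where $c_i\in\BC[[s]]^\times$ and
$g\in G(\BC[[s]])$ has $g(0)$ in the unipotent radical of $B$. The assertion on weights
follows. Moreover $g=ug'$, where $u\in U_{\alpha_j}$ and $g'-1$ strictly raises our
grading. Hence $\bott(p)=ux$. The same argument at $\infty$ applies to $\topp(p)$.

The converse holds because the sets $R_{x,y}$ partition $\CM$, and distinct
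$\BT$-fixed points lie in distinct $U_{\pm\alpha_j}$-orbits.
\end{proof}

Let $\CP$ be the free $\BZ[t]$-module with basis $\CX$. Writing $\sQ^bv$ for $(v,b)$,
we view it as a free $\BZ[t][\sQ^{\pm1}]$-module with basis $W^L$. Define
$\sQ$-linear operators on $\CP$ by
\[
H_jy=\begin{cases}
s_jy+(t-1)y&\text{if $y$ is $j$-positive},\\
t\,s_jy&\text{if $y$ is $j$-negative},\\
t\,y&\text{if $y$ is $j$-neutral}.
\end{cases}
\]
They satisfy $(H_j-t)(H_j+1)=0$. After rescaling $(v,b)$ by $t^{-\ell(v)}$, the $H_j$
with $j\in I$ act on the span of $W^L\times\{b\}$ as in Deodhar's parabolic module
\cite{Deo}, with the Bruhat order reversed. So they define an action of the finite
Hecke algebra.

A representative of $s_j$ in $S_j$ acts on $\bP$ and normalizes $\BT$. It induces a
semilinear involution $s_j$ of $\CK$, so $\partial_j$ and $T_j$ act on $\CK$ by
\eqref{eq:DL}. On formal sums $\sum_ym_y\,y$ with $m_y\in\CK$, define
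\[
\bT_j(m\,y)=(s_jm)\,H_jy+(\partial_jm)\,y,\qquad\text{and put}\qquad
\Psi(x)=\sum_{y\in\CX}[R_{x,y}]\,y .
\]

\begin{prop}\label{prop:rec}
If $x$ is $j$-positive, then $\bT_j\Psi(x)=\Psi(s_jx)$. If $x$ is $j$-neutral, then
$\bT_j\Psi(x)=t\Psi(x)$.
\end{prop}

\begin{proof}
Write $\alpha=\alpha_j$, $k=k(\alpha)$, and $\bk=k(-\alpha)$. We compare the
coefficients of $y$ and $s_jy$, where $y$ is $j$-positive or $j$-neutral.

Each of the orbits $O=S_jx$ and $O'=S_jy$ is a point or a copy of $\BP^1$. In the
second case we call its $j$-positive fixed point $0$ and the other one $\infty$. The
$U_\alpha$-orbits in $O$ are then $\{0\}$ and its complement, and the
$U_{-\alpha}$-orbits in $O'$ are $\{\infty\}$ and its complement.

Let $Z$ be the union of the sets $R_{x_1,y_1}$ with $x_1\in\{x,s_jx\}$ and
$y_1\in\{y,s_jy\}$. By Lemma~\ref{lem:cells}, $Z$ is stable under $S_j\rtimes\BT$ and
has an equivariant map
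\[
(\pi,\pi',f):Z\longrightarrow O\times O'\times\bP,
\]
where $\pi=\bott$, $\pi'=\topp$, and $f$ is the inclusion. The sets $R_{x_1,y_1}$ are
the preimages of the $U_\alpha\times U_{-\alpha}$-orbits in $O\times O'$.

The relations to be proved among the classes of these preimages make sense for any
$S_j\rtimes\BT$-variety $Z$ with such a map, and they are additive in $Z$. By
stratification, equivariant resolution of singularities, and induction on the
dimension, we may assume that $Z$ is smooth and projective.

Suppose first that $x$ and $y$ are both $j$-positive. Let $A,B,C,D\in\CK$ be the
classes of the preimages indexed by $(x,y)$, $(x,s_jy)$, $(s_jx,y)$, $(s_jx,s_jy)$. Thus
$A+B$, $B+D$, and $B$ are the classes of $\pi^{-1}(0)$, of $\pi'^{-1}(\infty)$, and of
their intersection. In the localized $K$-group of $\BP^1$ we have
$1=\epsilon_0+\epsilon_\infty$, where
\[
\epsilon_0=\frac{[\CO_0]}{1-X^{-\alpha}},\qquad
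\epsilon_\infty=\frac{[\CO_\infty]}{1-X^{\alpha}} .
\]
For $a,b\in\{0,\infty\}$, put
$m_{ab}=f_*\bigl(\lambda_{-t}(\Omega^1_Z)\cdot\pi^*\epsilon_a\cdot\pi'^*\epsilon_b\bigr)$.
Their sum is $A+B+C+D$. Since $\Omega_Z^1$ is $S_j$-equivariant,
$s_jm_{00}=m_{\infty\infty}$ and $s_jm_{0\infty}=m_{\infty0}$.

By equivariance, $\pi$ and $\pi'$ are smooth, and $(\pi,\pi')$ is smooth over the open
$S_j$-orbit, which contains $(0,\infty)$. Restricting $\Omega^1_Z$ to the three smooth
fibers gives
\[
m_{00}+m_{0\infty}=\bk\,(A+B),\qquad
m_{0\infty}+m_{\infty\infty}=k\,(B+D),\qquad
m_{0\infty}=k\bk\,B .
\]
The first equation yields $A+B+C+D=\bk(A+B)+k\,s_j(A+B)$. The three equations together
yield $m_{00}=\bk(A+(1-k)B)$ and $m_{\infty\infty}=k(D+(1-\bk)B)$. Using
$s_jm_{00}=m_{\infty\infty}$, we obtain
\begin{equation}\label{eq:two}
C+D=T_j(A+B),\qquad D=s_jA+\partial_jB .
\end{equation}
Hence $C=(t-1)s_jA+t\,s_jB+\partial_jA$. This says exactly that
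$\bT_j(A\,y+B\,s_jy)=C\,y+D\,s_jy$.

Next let $x$ be $j$-neutral and $y$ be $j$-positive. The same computation for $\pi'$
alone gives $A+B=kB+\bk\,s_jB$, which is $s_j$-invariant. It follows that
$T_j(A+B)=t(A+B)$ and $s_jA+\partial_jB=tB$. So \eqref{eq:two} holds with $(C,D)$
replaced by $(tA,tB)$, as required.

Finally let $y$ be $j$-neutral, so that $\bT_j(A\,y)=(T_jA)\,y$. If $x$ is
$j$-positive, the computation for $\pi$ alone gives $A+C=\bk A+k\,s_jA$, that is,
$C=T_jA$. If $x$ is $j$-neutral, then $s_jA=A$ and $T_jA=tA$.
\end{proof}

\subsection{Leading terms.}

\begin{lem}\label{lem:limit}
Let $U\subset\Mor_d$ be a $\BT$-stable constructible set.
\begin{enumerate}
\item If $\lambda=\sum_{i\in K}\lambda_i\varpi_i$ is dominant and
$\sum_i\lambda_id_i>0$, then $\chi_t(U,\lambda)$ involves only monomials $X^\mu$ with
$\mu\in\Pi^\circ(\lambda)$.
\item If $d\ne0$, then $\loc{U}{e}$ is a power series in the $X^{-\alpha_i}$ over
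$\BC(q,t)$, with constant term zero.
\end{enumerate}
\end{lem}

\begin{proof}
By additivity, we may assume that $U$ is smooth. Choose a smooth projective equivariant
compactification $\bar U\to\bP$ with simple normal crossing boundary $D=\bigcup_rD_r$.
Let $\sigma\in Q^\vee$ be regular, and let $w\in W$ be such that $w^{-1}\sigma$ is
antidominant. Let $\val$ be the valuation on rational functions with
$\val(X^\mu)=\pair{\mu}{\sigma}$, trivial on $\BC(q,t)$; on a Laurent polynomial it is
the minimum over the monomials.

Apply localization to \eqref{eq:log}. Consider the contribution of a component $F$ of
$\bar U^\BT$. Apart from a class on $F$ with trivial weights, it is a product over the
Chern roots $N$ of the normal bundle, with factors
\[
\frac{(1-t)N^\vee}{1-N^\vee}\quad\text{if $N$ is normal to some $D_r\supset F$},
\qquad
\frac{1-tN^\vee}{1-N^\vee}\quad\text{otherwise}.
\]
If $N$ has weight $\gamma$, then $N^\vee$ is $X^\gamma$ times a unipotent class. So every
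factor has valuation $\ge0$, and a factor of the first kind has positive valuation if
$\pair{\gamma}{\sigma}>0$.

The image of $F$ in the $i$-th factor of $\bP$ consists of vectors of a single
$T$-weight $\mu_i$. We claim that \emph{if $\mu_i=w\varpi_i$ for some $i$ with $d_i>0$,
then the contribution of $F$ has positive valuation.}

Suppose not. Then the normal weight $\gamma$ of every $D_r\supset F$ satisfies
$\pair{\gamma}{\sigma}\le0$. Let $F'\supset F$ be the component of the $\sigma$-fixed
locus, and let $F^-$ be the Bia{\l}ynicki-Birula cell of points $u$ with
$\lim_{c\to\infty}\sigma(c)u\in F'$. It is smooth, and its tangent space at a point of
$F$ is the sum of the weight spaces with $\pair{\gamma}{\sigma}\le0$. A general point of
$F$ lies only on those $D_r$ that contain $F$, and there $F^-$ is tangent to none of
them. So $F^-$ contains a point $p\in U$.

The highest $\sigma$-weight occurring in $p_i$ is then $\pair{w\varpi_i}{\sigma}$. This
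is the lowest $\sigma$-weight of $V_i$, and it is attained only on $v_{w\varpi_i}$. Hence
$p_i\in v_{w\varpi_i}\otimes\BC[s]$. Since $p_i$ has no zeros, $d_i=0$. This
contradiction proves the claim.

(1) Twisting by $\CO(\lambda)$ adds $\sum_i\lambda_i\pair{\mu_i}{\sigma}$ to the valuation
of the contribution of $F$. This number is at least $\pair{w\lambda}{\sigma}$, and the
claim applies when equality holds. So every $X^\mu$ occurring in $\chi_t(U,\lambda)$
satisfies $\pair{\mu}{\sigma}>\min_{u\in W}\pair{u\lambda}{\sigma}$ for all regular
$\sigma$. Thus $\mu$ lies in the convex hull of $W\lambda$ and not in $W\lambda$. The
action of the center of $G$ shows that $\mu\in\lambda+Q$.

(2) The $T$-weights of the tangent space of $\bP$ at $e$ lie in $-Q^+$. So $\loc{U}{e}$
expands as a series supported on finitely many translates of $-Q^+$ in $Q$. It is the sum
of the contributions of the components $F$ lying over $e$. By the claim, it has positive
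valuation for every strictly antidominant $\sigma$. Hence only monomials $X^{-\nu}$ with
$\nu\in Q^+\setminus\{0\}$ occur.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}.}
Put $\Psi_\lambda(x)=\sum_y\chi_t(R_{x,y},\lambda)\,y$. Since $\CO(\lambda)$ is
$S_j$-equivariant, Proposition~\ref{prop:rec} holds for $\Psi_\lambda$, with $s_j$ and
$\partial_j$ acting on Laurent polynomials. The space $M_0$ is the point $e$. So
Lemma~\ref{lem:limit}(1) gives
\begin{equation}\label{eq:shape}
\Psi_\lambda(e)=\sum_{\mu\in\Pi(\lambda)}X^\mu\psi_\mu,\qquad
\psi_\lambda=e,\qquad \psi_\mu=0\quad(\mu\in W\lambda\setminus\{\lambda\}),
\end{equation}
where each $\psi_\mu$ is a vector indexed by $W^L$ with entries in
$\BZ[t,q^{\pm1}][[\sQ]]$.

\subsubsection{The eigenvalue equation.}
Let $\beta\in Q^\vee$ be dominant, and choose a reduced expression
$\tau_\beta=s_{j_1}\cdots s_{j_l}$. The roots
$\gamma_r=s_{j_l}\cdots s_{j_{r+1}}\alpha_{j_r}$ are the $\alpha+m\delta$ with
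$\alpha\in\Delta^+$ and $0\le m<\pair{\alpha}{\beta}$. Hence $s_{j_{r+1}}\cdots s_{j_l}e$
is $j_r$-neutral if the corresponding $\alpha$ lies in $\Delta_L^+$, and is
$j_r$-positive otherwise.

Put $\mathbf Y^\beta=\bT_{j_1}\cdots\bT_{j_l}$ and $c=\pair{2\rho_L}{\beta}$.
Proposition~\ref{prop:rec} gives
$\mathbf Y^\beta\Psi_\lambda(e)=t^c\Psi_\lambda(\tau_\beta e)$. By \eqref{eq:transl},
this becomes
\begin{equation}\label{eq:eigen}
\mathbf Y^\beta\,\Psi_\lambda(e)=t^c\,q^{-\pair{\lambda}{\beta}}\,\sQ^{-\beta}\,\Psi_\lambda(e).
\end{equation}

\subsubsection{Rationality and convergence.}
Take $\beta$ regular. For a real affine root $\gamma$, put
$\nabla_\gamma=(1-t)(1-X^{-\gamma})^{-1}(1-s_\gamma)$. Then
$\bT_j=s_j\circ(H_j+\nabla_{\alpha_j})$, where $s_j$ and $\nabla_{\alpha_j}$ act on the
coefficients only. Consequently
\[
\mathbf Y^\beta=\tau_\beta\circ(H_{j_1}+\nabla_{\gamma_1})\cdots(H_{j_l}+\nabla_{\gamma_l}).
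\]

Write $\nu\prec\mu$ if $|\nu|<|\mu|$, or if $|\nu|=|\mu|$ and $\nu>\mu$. Let
$\gamma=\alpha+m\delta$ with $\alpha\in\Delta^+$, and let $\mu\in\Pi(\lambda)$. Expanding
the geometric series shows that $\nabla_\gamma X^\mu$ is $(1-t)X^\mu$ or $0$, plus a
$\BZ[t,q^{\pm1}]$-combination of the $X^\nu$ with $\nu\in\Pi(\lambda)$ and $\nu\prec\mu$.
So $\sQ^\beta\mathbf Y^\beta$ is block triangular. Its diagonal block at $\mu$ is
$q^{-\pair{\mu}{\beta}}N_\mu$, where
\[
N_\mu=\sQ^\beta(H_{j_1}+\eta_1)\cdots(H_{j_l}+\eta_l),\qquad\eta_r\in\{0,1-t\}.
\]

The matrix of $N_\mu$ in the basis $W^L$ has entries in $\BZ[t][\sQ]$. Indeed, the product
of the factors $H_{j_r}+\eta_r$ sends $y$ to a combination of the $uy$ with
$u\le\tau_\beta$ in the Bruhat order. Such a $u$ has the form $\tau_{\beta'}u'$, with
$u'\in W$ and $\beta'$ in the convex hull of $W\beta$. So it lowers the exponent of
$\sQ_i$ by at most $\pair{\varpi_i}{\beta}$.

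For $\mu\in\Pi^\circ(\lambda)$, the coefficient of $X^\mu$ in \eqref{eq:eigen} now reads
\begin{equation}\label{eq:solve}
\bigl(t^c-q^{\pair{\lambda-\mu}{\beta}}N_\mu\bigr)\psi_\mu=\sum_{\nu\succ\mu}N_{\mu\nu}\psi_\nu ,
\end{equation}
where the $N_{\mu\nu}$ are the off-diagonal blocks of
$q^{\pair{\lambda}{\beta}}\sQ^\beta\mathbf Y^\beta$. Their entries lie in
$\BZ[t,q^{\pm1},\sQ^{\pm1}]$.

Since $\pair{\lambda-\mu}{\beta}>0$, the matrix on the left of \eqref{eq:solve} is
invertible over $\BZ[t^{\pm1}]((q))[[\sQ]]$. Its inverse is a geometric series with entries
in $\BZ[t^{\pm1}][\sQ][[q]]$. By \eqref{eq:shape} and descending induction on $\prec$,
equation \eqref{eq:solve} determines every $\psi_\mu$. The induction also shows that the
entries of $\psi_\mu$ lie in $\BZ[t^{\pm1},\sQ^{\pm1}]((q))$. In other words, only finitely
many degrees $d$ contribute below any given power of $q$. By Cramer's rule, these entries
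are rational in $\sQ$.

For $w\in W^L$, apply Proposition~\ref{prop:rec} along a reduced word
$w=s_{i_1}\cdots s_{i_r}$. This gives
\begin{equation}\label{eq:Tw}
\Psi_\lambda((w,0))=\bT_{i_1}\cdots\bT_{i_r}\Psi_\lambda(e).
\end{equation}
So rationality and convergence hold for all $w$ and $v$.

\subsubsection{Summation over all degrees.}
Let $\Sigma$ be the map that replaces every $y\in\CX$ by $1$. By the previous step, it is
defined on the series under consideration. Since $\Sigma(H_jy)=t$ for all $y$, we have
$\Sigma\circ\bT_j=T_j\circ\Sigma$. By \eqref{eq:eigen}, $\Sigma\Psi_\lambda(e)$ is a common
eigenvector of the $\mathsf Y^\beta$. By \eqref{eq:shape}, it has the form \eqref{eq:E}.
Hence it is $E_\lambda$. Equation \eqref{eq:Tw} then gives
$\Sigma\Psi_\lambda((w,0))=T_wE_\lambda$. Summing over $w$ and using \eqref{eq:P} gives
$P_\lambda$. \qed

\subsection{Proof of Theorem~\ref{thm:J}.}
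Let $\mathbb F$ be the field of meromorphic functions of
$(X,q,t)\in T\times\{0<|q|<1\}\times\BC$, on which $W_\af$ acts. For $x\in\CX$, put
$n_x=\prod_\gamma k(\gamma)\in\mathbb F$, where $\gamma$ runs over the positive real affine
roots with $\pair{x_i}{\gamma^\vee}<0$ for some $i\in K$. This product converges, and
depends only on the $W^L$-component of $x$. Note that $n_e$ is the product in the statement
of the theorem.

Write $k=k(\alpha_j)$ and $\bk=k(-\alpha_j)$. The reflection $s_j$ permutes the positive
affine roots other than $\alpha_j$. Hence $n_{s_jx}=k\,s_j(n_x)$ if $x$ is $j$-positive, and
$n_x=s_j(n_x)$ if $x$ is $j$-neutral. Put
\[
\Phi(x)=\sum_y\loc{R_{x,y}}{x}\,y,\qquad F(x)=\Phi(x)/n_x .
\]

\subsubsection{The local recursion.}
In Proposition~\ref{prop:rec}, take the coefficient of the fixed point $s_jx$. If $x$ is
$j$-positive, then $s_jx$ is not in the closure of $R_{x,y}$, by the last assertion of
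Lemma~\ref{lem:cells}. Using \eqref{eq:DL}, we find that
\[
(H_j+1-\bk)\,s_j(\Phi(x))=\begin{cases}
\Phi(s_jx)&\text{if $x$ is $j$-positive},\\
k\,\Phi(x)&\text{if $x$ is $j$-neutral}.
\end{cases}
\]
Here $s_j$ acts on the coefficients only. In both cases,
\begin{equation}\label{eq:qKZ}
k\,F(s_jx)=(H_j+1-\bk)\,s_j(F(x)).
\end{equation}
The quadratic relation gives $(H_j+1-\bk)(H_j+1-k)=k\bk$. So \eqref{eq:qKZ} for $x$ implies
\eqref{eq:qKZ} for $s_jx$, and it holds for all $x\in\CX$.

Let $W_\af$ act on functions $g$ on $\CX$ by $(ug)(x)=u\bigl(g(u^{-1}x)\bigr)$. Applying
$s_j$ to \eqref{eq:qKZ}, we obtain
\begin{equation}\label{eq:dagger}
H_jF=T_j^\dagger F,\qquad\text{where}\quad T_j^\dagger=t+k(-\alpha_j)(s_j-1).
\end{equation}
The $T_j^\dagger$ are the Demazure-Lusztig operators in the inverted variables. We use the
standard identity \cite[Section 5.5]{Mac2}
\begin{equation}\label{eq:sym}
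\sum_{w\in W}T_w^\dagger=\Bigl(\sum_{w\in W}w\Bigr)\circ\prod_{\alpha\in\Delta^+}k(\alpha).
\end{equation}
Applied to $1$, it says that $\sum_ww\bigl(\prod_\alpha k(\alpha)\bigr)=\sum_wt^{\ell(w)}$.
The same holds for parabolic subgroups of $W$.

\subsubsection{The scalar equation.}
Let $\phi:\CP\to\BZ[t][\sQ^{\pm1}]$ be the $\sQ$-linear map with $\phi(v)=1$ for all
$v\in W^L$. It satisfies $\phi\circ H_j=t\phi$ for $j\in I$. The definition of $H_j$ shows
that every $\sQ$-linear map with this property is a multiple of $\phi$.

Put $g=\phi\circ F$, a function from $\CX$ to $\mathbb F[[\sQ]][\sQ^{-1}]$. By
\eqref{eq:dagger}, $g$ is $W$-invariant. By \eqref{eq:transl},
\begin{equation}\label{eq:ge}
g((e,a))=\sQ^a\,J^Y/n_e .
\end{equation}

The map $\phi\circ H_0\circ\sum_{w\in W}H_w$ has the property above, so it equals $c_1\phi$
for some $c_1\in\BZ[t][\sQ^{\pm1}]$. Apply it to $F$. By \eqref{eq:dagger} and
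\eqref{eq:sym},
\[
\sum_{w\in W}w\Bigl(\prod_{\alpha\in\Delta^+}k(\alpha)\cdot
\bigl(t+k(\theta-\delta)(s_0-1)\bigr)g\Bigr)=c_1g .
\]
Since $g$ is $W$-invariant, $ws_0g=\tau_{w\theta^\vee}g$. The terms coming from the summand
$t$ add up to $t\sum_wt^{\ell(w)}$ times $g$. In the other terms, sum first over the
stabilizer of $\theta$. This replaces the product over the positive roots orthogonal to
$\theta$ by a nonzero polynomial in $t$, and leaves $A_{\theta^\vee}$. Therefore
\[
\sum_{\beta\in W\theta^\vee}A_\beta(\tau_\beta-1)\,g=c_2\,g
\qquad\text{for some }c_2\in\BC(t)[\sQ^{\pm1}].
\]

Evaluate this at $e$. We have $\tau_{-\beta}e=(e,a)$ with $a_i=\pair{\varpi_i}{\beta}$, so
\eqref{eq:ge} gives
\[
\mathcal D\,(J^Y/n_e)=c_2\cdot J^Y/n_e ,
\]
where $\sQ_j=1$ for $j\in L$. By Lemma~\ref{lem:limit}(2), $J^Y$ is a power series in the
$X^{-\alpha_i}$ over $\BC(q,t)[[\sQ]]$, with constant term $\loc{M_0}{e}=1$. By the
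$q$-binomial theorem, so is $1/n_e$. The uniqueness in Lemma~\ref{lem:HC} holds over any
extension of the coefficient field, and it gives
$J^Y/n_e=\Gamma(X;\sQ)|_{\sQ_j=1\ (j\in L)}$. \qed

\begin{thebibliography}{LNSSS}

\bibitem[AMSS]{AMSS} P.~Aluffi, L.~C.~Mihalcea, J.~Sch\"urmann, and C.~Su,
Motivic Chern classes of Schubert cells, Hecke algebras, and applications to Casselman's
problem, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[BF1]{BF1} A.~Braverman and M.~Finkelberg,
Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds,
J. Amer. Math. Soc. 27 (2014).

\bibitem[BF2]{BF2} A.~Braverman and M.~Finkelberg,
Weyl modules and $q$-Whittaker functions, Math. Ann. 359 (2014).

\bibitem[BFS]{BFS} A.~Braverman, M.~Finkelberg, and J.~Shiraishi,
Macdonald polynomials, Laumon spaces and perverse coherent sheaves,
Contemp. Math. 610 (2014).

\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik, and A.~Okounkov,
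Quantum cohomology of the Springer resolution, Adv. Math. 227 (2011).

\bibitem[BSY]{BSY} J.-P.~Brasselet, J.~Sch\"urmann, and S.~Yokura,
Hirzebruch classes and motivic Chern classes for singular spaces, J. Topol. Anal. 2 (2010).

\bibitem[Che]{Che} I.~Cherednik,
Quantum Knizhnik-Zamolodchikov equations and affine root systems,
Comm. Math. Phys. 150 (1992).

\bibitem[Deo]{Deo} V.~Deodhar,
On some geometric aspects of Bruhat orderings II, J. Algebra 111 (1987).

\bibitem[FRW]{FRW} L.~Feh\'er, R.~Rim\'anyi, and A.~Weber,
Motivic Chern classes and $K$-theoretic stable envelopes,
Proc. Lond. Math. Soc. 122 (2021).

\bibitem[GL]{GL} A.~Givental and Y.-P.~Lee,
Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups,
Invent. Math. 151 (2003).

\bibitem[Kat1]{Kat1} S.~Kato,
Demazure character formula for semi-infinite flag varieties, Math. Ann. 371 (2018).

\bibitem[Kat2]{Kat2} S.~Kato,
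On quantum $K$-groups of partial flag manifolds, arXiv:1906.09343.

\bibitem[KKM]{KKM} S.~Kato, A.~Khoroshkin, and I.~Makedonskyi,
Categorification of DAHA and Macdonald polynomials, preprint (2021).

\bibitem[KZ]{KZ} P.~Koroteev and A.~Zeitlin,
qKZ/tRS duality via quantum $K$-theoretic counts, Math. Res. Lett. 28 (2021).

\bibitem[LNSSS]{LNSSS} C.~Lenart, S.~Naito, D.~Sagaki, A.~Schilling, and M.~Shimozono,
A uniform model for Kirillov-Reshetikhin crystals II, Int. Math. Res. Not. (2017).

\bibitem[LNSX]{LNSX} C.~Lenart, S.~Naito, D.~Sagaki, and W.~Xu,
Quantum $K$-theoretic divisor axiom for flag manifolds,
with an appendix by L.~C.~Mihalcea and W.~Xu, preprint (2025).

\bibitem[LS]{LS} G.~Letzter and J.~Stokman,
Macdonald difference operators and Harish-Chandra series,
Proc. Lond. Math. Soc. 97 (2008).

\bibitem[Mac1]{Mac1} I.~G.~Macdonald,
Orthogonal polynomials associated with root systems, S\'em. Lothar. Combin. 45 (2000).

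\bibitem[Mac2]{Mac2} I.~G.~Macdonald,
Affine Hecke Algebras and Orthogonal Polynomials, Cambridge University Press, 2003.

\bibitem[MNS]{MNS} L.~C.~Mihalcea, H.~Naruse, and C.~Su,
Left Demazure-Lusztig operators on equivariant (quantum) cohomology and $K$-theory,
Int. Math. Res. Not. (2022).

\bibitem[Neg]{Neg} A.~Negu\c{t},
Laumon spaces and the Calogero-Sutherland integrable system, Invent. Math. 178 (2009).

\bibitem[Web]{Web} A.~Weber,
Hirzebruch class and Bia{\l}ynicki-Birula decomposition, Transform. Groups 22 (2017).

\end{thebibliography}

\end{document}
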